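\documentclass[prl,aps,twocolumn]{revtex4}
\usepackage{amsmath,amssymb}

\newcommand{\half}{{\textstyle\frac12}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\re}{{\rm e}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\cM}{{\cal M}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cB}{{\cal B}}

\begin{document}

\title{Dissipation and decoherence in an anharmonic quantum oscillator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The long-time limit of the reduced density matrix is found for a quantum particle coupled to an oscillator environment, with no restriction on the size of the anharmonicity or of the friction. Double wells and all other confining polynomial potentials are included. It is proved that, at any positive temperature, a prepared initial state returns to equilibrium and the interference between two slits vanishes in trace norm. For smooth spectral densities the one condition imposed on the dissipation, that it vanish at no positive frequency, is shown to be sharp. The same argument gives return to equilibrium in the spin-boson model for every non-zero coupling and tunneling amplitude.
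\end{abstract}
\maketitle

\section{I. Introduction}

Some years ago Ambegaokar \cite{VA} used normal modes and the Debye-Waller identity to follow the reduced density matrix of a damped oscillator whose equilibrium has been disturbed by an aperture. He argued from the free-particle limit that coherence is not lost without dissipation, and cautioned that his calculation was tied to the harmonic potential. That restriction is removed here. No closed formula can then be expected, but the long-time limit can still be determined. Any friction, however weak or strong, destroys the coherence completely and restores equilibrium.

That an anharmonic quantum oscillator should equilibrate was conjectured by Benguria and Kac \cite{BK}. Maassen \cite{HM} proved it for small, smooth perturbations of a harmonic well by summing the Dyson series, and the method has been refined since \cite{MK,MB}. Maassen and Botvich \cite{MB} point out that it cannot reach a non-convex potential, which leaves the metastable wells of Caldeira and Leggett \cite{CL} without a rigorous treatment. For sub-systems with finitely many levels, return to equilibrium is known at weak coupling \cite{JP,DJ}, and for the spin-boson model at any coupling if the tunneling is small enough \cite{KMS}. The fully coupled problem is posed in ref.\cite{JSM}. Its classical counterpart was solved by Jak\v{s}i\'c and Pillet \cite{JPcl}, and the theorem below has the same spectral form as theirs.

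The argument uses no expansion. A motion that never dies out cannot be affected by a wave that has yet to arrive, or by one that has already left, so it must commute with both. But the difference between the outgoing and incoming waves is a record of the particle's trajectory, and from the two waves every observable can be rebuilt. Only constants commute with every observable. Sections IV and V turn these remarks into a proof. The price of the generality is that no rate of relaxation is obtained, whereas several of the perturbative treatments give one.

\section{II. Model and Preliminaries}

With $\hbar=1$, unit mass, and a continuum of environmental oscillators, the Hamiltonian is
\be\label{H}
H=\half P^2+V(Q)+\half\int_0^\infty\! d\omega\,\big[P_\omega^2+(\omega Q_\omega+a_\omega Q)^2\big],
\ee
where $a_\omega^2=2J(\omega)/\pi\omega$ and $J$ is the spectral density as defined in ref.\cite{VA}. I assume that, for all $0<\omega_1<\omega_2<\infty$,
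\be\label{J}
\int_0^\infty\frac{J(\omega)}{\omega}\,d\omega<\infty,\qquad
\int_{\omega_1}^{\omega_2}\frac{d\omega}{J(\omega)}<\infty .
\ee
The first condition makes the coefficient of $Q^2$ finite. For continuous $J$ the second holds whenever $J>0$ on $(0,\infty)$. Ohmic friction with an exponential or Drude cut-off is allowed, as are the sub-ohmic and super-ohmic forms $\eta\omega^s\re^{-\omega/\omega_c}$, $s>0$. The potential is any Borel function which, up to an additive constant, has the form
\be\label{V}
V(x)=\half\Omega_0^2x^2+v(x),\qquad 0\le v(x)\le c_0\re^{c_0|x|},
\ee
for some $\Omega_0,c_0>0$. The inverse temperature is any $0<\beta<\infty$.

As in refs.\cite{HM,MK}, the infinite system is defined by starting from the harmonic case $v=0$. Its potential energy is half the squared norm of
\[
B(x_0,x_\omega)=(\Omega_0x_0,\ \omega x_\omega+a_\omega x_0)
\]
in $\mathbb R\oplus L^2(0,\infty)$. The operator $B$ is closed and injective, and the normal mode frequencies are the spectrum of $D=(B^*B)^{1/2}$. Linear observables are written
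\be\label{phi}
\phi(\xi)=u_0Q+w_0P+\int d\omega\,(u_\omega Q_\omega+w_\omega P_\omega),
\ee
with real test functions $\xi=(u,w)$ such that $(1+\omega^{-1})u_\omega$ and $(1+\omega)w_\omega$ are square integrable. These $L^2$ norms, with $|u_0|$ and $|w_0|$, define $\|\xi\|$. The conditions say that $u\in{\rm Ran}\,B^*={\rm Dom}\,D^{-1}$ and $w\in{\rm Dom}\,B={\rm Dom}\,D$, so they are preserved by the harmonic motion $\dot u=-D^2w$, $\dot w=u$. Equilibrium is given by the Debye-Waller formula $\lan\re^{i\phi}\ran_0=\exp[-\half\lan\phi^2\ran_0]$, with
\be\label{var}
\lan\phi^2\ran_0=\Big(u,\frac{\coth\half\beta D}{2D}\,u\Big)+\Big(w,\frac{D\coth\half\beta D}{2}\,w\Big).
\ee
This is bounded by a constant times $\|\xi\|^2$.

The following facts are standard \cite{AW,BR}. The harmonic equilibrium state is represented by the vacuum $\Psi_0$ of a doubled Fock space $\cH$, on which $\re^{i\phi(\xi)}$ is strongly continuous in $\xi$. These operators generate a von Neumann algebra $\cM$, whose commutant is denoted $\cM'$. Because $D$ has no kernel, $\cM$ is a factor: $\cM\cap\cM'$ contains only constants. The vector $\Psi_0$ is cyclic and separating, meaning that $\cM\Psi_0$ and $\cM'\Psi_0$ are both dense, and it obeys the Kubo-Martin-Schwinger (KMS) condition for the harmonic evolution $\tau^0_t(A)=\re^{itL_0}A\re^{-itL_0}$. The modular conjugation $\Theta$ exchanges $\cM$ and $\cM'$. Finally $\cM=\cB\otimes\cM_E$, where $\cB$ consists of all bounded operators of the sub-system and $\cM_E$ is the factor generated by the environment.

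In imaginary time the harmonic co-ordinate is a stationary gaussian process $x(s)$ of period $\beta$, with
\be\label{cov}
\mathbb E[x(s)x(0)]=\int d\mu(\omega)\,\frac{\cosh\omega(\half\beta-s)}{2\omega\sinh\half\beta\omega}
\ee
for $0\le s\le\beta$. Here $\mu$, the spectral measure of $D$ in the vector $(1,0)$, is the continuum form of the weights $X_{0\nu}^2$ of ref.\cite{VA}.

\section{III. Time evolution of the reduced density matrix}

The term $v(Q)$ is added in the Appendix. The outcome is an evolution $\tau_t$ of $\cM$ and a cyclic, separating KMS vector $\Psi$, with the same conjugation $\Theta$. Write $\lan A\ran=(\Psi,A\Psi)$, and define the Liouvillian $L$ by
\be
U_tA\Psi=\tau_t(A)\Psi,\qquad U_t=\re^{itL}.
\ee
Equilibrium averages are given by the usual path integral. For real bounded $f$ and $g$,
\begin{align}\label{FK}
&(\Psi,f(Q)\,\Theta g(Q)\Theta\,\Psi)\nonumber\\
&\qquad=Z^{-1}\,\mathbb E\big[f(x(0))\,g(x(\half\beta))\,\re^{-\int_0^\beta v(x(s))ds}\big],
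\end{align}
where $Z>0$ normalizes the weight.

The initial condition is that of refs.\cite{HA,VA}, in which equilibrium is disturbed at $t=0$ by a bounded aperture function $\alpha(Q)$. To isolate interference terms, allow two real apertures and define the sub-system operator $\rho_{12}(t)$ by
\be\label{rho}
{\rm Tr}[\rho_{12}(t)A]=\lan\alpha_2(Q)\,\tau_t(A)\,\alpha_1(Q)\ran,\quad A\in\cB .
\ee
For $\alpha_1=\alpha_2$ this is the reduced density matrix, Eq.(13) of ref.\cite{VA}. For $\alpha_1=\alpha_2=1$ it is the equilibrium one, $\rho_{eq}$, which includes the full effect of the coupling.

\medskip\noindent{\bf Theorem.} {\it Assume Eqs.(\ref{J}) and (\ref{V}). Then the spectrum of $L$ is purely absolutely continuous, apart from the simple eigenvalue $0$ belonging to $\Psi$. For every density matrix $\varrho$ on $\cH$ and every $A\in\cM$,
\be\label{mix}
\lim_{t\to\pm\infty}{\rm Tr}[\varrho\,\tau_t(A)]=\lan A\ran ,
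\ee
and for all bounded apertures
\be\label{main}
\lim_{t\to\pm\infty}\big\|\rho_{12}(t)-\lan\alpha_2\alpha_1\ran\,\rho_{eq}\big\|_1=0 ,
\ee
where $\|\cdot\|_1$ is the trace norm.}
\medskip

The two limits follow from the spectral statement. For $C\in\cM'$ the Riemann-Lebesgue lemma gives
\[
(C\Psi,\tau_t(A)C\Psi)=(C^*C\Psi,U_tA\Psi)\to\|C\Psi\|^2\lan A\ran ,
\]
and since the vectors $C\Psi$ are dense this proves Eq.(\ref{mix}). Density matrices which converge weakly to a density matrix converge in trace norm \cite{DA}. Apply this to the reduced states of the vectors $(\alpha_1+i^n\alpha_2)\Psi$, $n=0,\dots,3$, and polarize, to obtain Eq.(\ref{main}).

Two properties of $Q$ will be needed for the spectral statement. First, Eq.(\ref{FK}) bounds the distribution of $Q$ by $Z^{-1}$ times a gaussian, so that
\be\label{tail}
\lan\re^{b|Q|}\ran<\infty\quad\hbox{for all }b .
\ee
Second, {\it no bounded function of $Q$ is conserved unless it is constant}. To see this, let $f$ be real and $f(Q)$ conserved. The KMS condition gives $\Theta f(Q)\Theta\Psi=\re^{-\beta L/2}f(Q)\Psi=f(Q)\Psi$. By Eq.(\ref{FK}), the average of $[f(x(0))-f(x(\half\beta))]^2$ with an almost surely positive weight then vanishes. But Eq.(\ref{cov}) shows that $x(0)$ and $x(\half\beta)$ have a non-degenerate joint gaussian distribution, so $f$ is constant almost everywhere.

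\section{IV. Incoming and outgoing waves}

Asymptotic fields, and the relation between input and output, are familiar tools \cite{HK}. They are needed here in a bounded form. Let $c(\omega)$ be smooth and complex, with compact support in $(0,\infty)$, and put
\be\label{yk}
y_\omega(t)=\frac{{\rm Re}[c(\omega)\re^{i\omega t}]}{\omega a_\omega},\quad
k(t)=\int d\omega\,\omega a_\omega y_\omega(t).
\ee
Then $y_\omega(t)$ is a free classical motion of the environment, and $k(t)$ decreases faster than any power. The second condition in Eq.(\ref{J}) makes $y$ and $\dot y$ square integrable, so that one may define
\be
\Phi_t=\int d\omega\,[\dot y_\omega(t)Q_\omega-y_\omega(t)P_\omega],\quad W_t=\tau_t(\re^{i\Phi_t}).
\ee

The environment obeys $\dot Q_\omega=P_\omega$ and $\dot P_\omega=-\omega^2Q_\omega-\omega a_\omega Q$, whatever the potential. The derivative of $\tau_t(\Phi_t)$ is therefore $k(t)Q(t)$, where $Q(t)=\tau_t(Q)$, and this commutes with $\tau_t(\Phi_t)$. With $q\equiv Q\Psi$ one obtains
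\be\label{eom}
\frac{d}{dt}W_t\Psi=ik(t)\,Q(t)W_t\Psi=ik(t)\,W_tU_tq .
\ee
The questions of domain are settled in the Appendix.

The right side has norm $|k(t)|\,\|q\|$, and changing the sign of $c$ replaces $W_t$ by $W_t^*$. Both $W_t$ and $W_t^*$ thus converge on $\Psi$, hence on $\cM'\Psi$, hence strongly. The limits $W_\pm\in\cM$ at $t\to\pm\infty$ are the outgoing and incoming waves, and
\be\label{cook}
\|(W_+-W_t)\Psi\|\le\|q\|\int_t^\infty|k(s)|\,ds .
\ee
The same bound holds for the adjoints, and a similar one for $W_-$.

The waves determine the trajectory. Replace $c$ by $\epsilon c$, with $c$ real, integrate Eq.(\ref{eom}) over all times, and let $\epsilon\to0$. Since $W_t\to1$ strongly at each $t$, dominated convergence gives
\be\label{inout}
\lim_{\epsilon\to0}\frac{(W_+-W_-)\Psi}{i\epsilon}=\int dt\,k(t)U_tq=\pi c(|L|)\,q .
\ee

\section{V. Absence of undamped motion}

The spectral statement will now be proved in four steps. Let $\cK$ be the real Hilbert space obtained by closing $\{A\Psi:A=A^*\in\cM\}$. It contains $q$, and $\cK+i\cK$ is dense in $\cH$. It is invariant under $U_t$, and so under every real, even, bounded Borel function of $L$. Note that
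\be\label{sym}
(z,C\Psi)=(\Psi,Cz)\quad\hbox{for }z\in\cK,\ C\in\cM' .
\ee
For such $z$ and $C$, and for $X\in\cM$, define
\be
\{z,X\}_C=(z,CX\Psi)-(X^*\Psi,Cz).
\ee
If $z=A\Psi$ this equals $(\Psi,C[A,X]\Psi)$. I shall therefore say that $z$ {\it commutes with} $X$ when it vanishes for all $C\in\cM'$.

Let $N=-N$ be a Borel set of Lebesgue measure zero, and $1_N(L)$ its spectral projection. It is enough to show, for every such set, that $1_N(L)\cK$ contains only multiples of $\Psi$.

\medskip\noindent{\it 1. Every vector in $1_N(L)\cK$ commutes with all $W_\pm$.}

For $x\in\cK$ the spectral theorem gives
\[
G(t)\equiv\{U_tx,W_+\}_C=\int\re^{i\lambda t}d\nu(\lambda),
\]
where $\nu$ is a finite complex measure and, because $N$ is symmetric, $\nu(N)=\{1_N(L)x,W_+\}_C$. Take first $x=A\Psi$, where $A$ is a self-adjoint finite linear combination of operators $\re^{i\phi(\xi)}$ with bounded test functions. By Kaplansky's density theorem such $x$ are dense in $\cK$. Replace $W_+$ by $W_t$, use Eq.(\ref{cook}), and note that $[\tau_t(A),W_t]=\tau_t([A,\re^{i\Phi_t}])$. For $\|C\|\le1$ the result is
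\be\label{Gbound}
|G(t)|\le\big\|[A,\re^{i\Phi_t}]\big\|+2\|x\|\|q\|\int_t^\infty|k(s)|\,ds .
\ee
The canonical commutation relations give
\[
\big\|[\re^{i\phi(\xi)},\re^{i\Phi_t}]\big\|\le\Big|\int d\omega\,[u_\omega y_\omega(t)+w_\omega\dot y_\omega(t)]\Big| ,
\]
which is square integrable in $t$ by Eq.(\ref{yk}) and Plancherel's theorem. Thus $G\in L^2(0,\infty)$.

Choose $h\in L^2(\mathbb R)$ whose Fourier transform equals $G$ for $t>0$. The finite measure $(d\nu-h\,d\lambda)/(1-i\lambda)$ then has vanishing Fourier transform for $t>0$, as is seen by writing $(1-i\lambda)^{-1}=\int_0^\infty ds\,\re^{-s+i\lambda s}$. By the theorem of F. and M. Riesz \cite{PK}, a finite measure with this property is absolutely continuous. Hence $\nu(N)=0$. Since $\{1_N(L)x,W_+\}_C$ is continuous in $x$, it vanishes on all of $\cK$. The same reasoning with $t<0$ applies to $W_-$.

\medskip\noindent{\it 2. Let $S\subset\cK$ be invariant under $U_t$. The operators in $\cM$ that commute with all of $S$ form a $\tau_t$-invariant von Neumann algebra $\cR_S$. If $\cR_S=\cM$, then $S$ contains only multiples of $\Psi$.}

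It is immediate from the definition and Eq.(\ref{sym}) that $\cR_S$ is a weakly closed, invariant linear space, containing $1$ and closed under adjoints. Products need an argument. Smoothing $\tau_t(X)$ with a narrow gaussian in $t$ approximates any $X\in\cR_S$, boundedly and strongly, by elements of $\cR_S$ for which $\tau_t(X)$ is entire in $t$. For an entire $X$ the operator $X^r=\Theta\,\tau_{-i\beta/2}(X)^*\Theta$ is the unique element of $\cM'$ with $X^r\Psi=X\Psi$, and $(XY)^r=Y^rX^r$. By Eq.(\ref{sym}),
\[
\{z,X\}_C=(\Psi,C(X^r-X)z),
\]
so that $z$ commutes with $X$ if and only if $Xz=X^rz$. If this holds for $X$ and $Y$, then
\[
XYz=XY^rz=Y^rXz=(XY)^rz .
\]
Taking strong limits shows that $\cR_S$ is an algebra.

Now suppose that $\cR_S=\cM$ and $z\in S$. Consider the closure in $\cH\oplus\cH$ of the vectors $C\Psi\oplus Cz$, $C\in\cM'$. It is invariant under $\cM'$, acting on both components. It is also invariant under each entire $X\in\cM$, which merely changes $C$ to $CX^r$. As $\cM$ is a factor, these operators together act irreducibly on $\cH$, and the projection on this subspace must be a numerical $2\times2$ matrix. By Eq.(\ref{sym}) the subspace is orthogonal to $z\oplus(-\Psi)$, so the matrix has rank one. Thus $z$ is a multiple of $\Psi$.

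\medskip\noindent{\it 3. Let $\cR\subset\cM$ be an invariant von Neumann algebra containing all $W_\pm$, and let $e$ project on the closure of $\cR\Psi$. If $q_0\equiv1_{\{0\}}(L)q$ lies in $e\cH$, then $\cR=\cM$.}

By Eq.(\ref{inout}), $c(|L|)q\in e\cH$. Letting $c$ increase to $1$ on $(0,\infty)$ gives $q-q_0\in e\cH$, and so $q\in e\cH$.

The passage from vectors to operators uses Takesaki's theorem \cite{MT}. For a subalgebra invariant under the evolution of a faithful KMS state, it provides a normal conditional expectation $E$ of $\cM$ onto $\cR$ with $eAe=E(A)e$, and it shows that $e$ commutes with $\Theta$. There are two consequences. An operator $A\in\cM$ belongs to $\cR$ as soon as $A\Psi\in e\cH$. Also, for each $C\in\cM'$ the operator $\tilde C=\Theta E(\Theta C\Theta)\Theta\in\cM'$ satisfies $eCe=\tilde Ce$.

Let $\psi\in e\cH$ be in the domain of $Q$. Since $Q$ commutes with $\cM'$,
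\begin{align*}
(C\Psi,Q\psi)&=(Cq,\psi)=(\tilde Cq,\psi)\\
&=(\tilde C\Psi,Q\psi)=(C\Psi,eQ\psi),
\end{align*}
whence $Q\psi\in e\cH$. By induction $Q^n\Psi\in e\cH$ for all $n$. Eq.(\ref{tail}) allows the exponential series to be summed, so $\re^{ibQ}\in\cR$. Thus $\cR$ contains the bounded functions of $Q$ and, being invariant, those of $Q(t)$.

It follows that $e$, which lies in $\cR'$, commutes with $Q(t)$. By Eq.(\ref{eom}) the vector $\psi_t=(1-e)W_t\Psi$ obeys $\dot\psi_t=ik(t)Q(t)\psi_t$, and has constant norm. It vanishes at $t=\infty$, and hence at $t=0$. Therefore $\re^{i\Phi_0}\in\cR$ for every $c$. The test functions of these $\Phi_0$ are dense among those of the environment, because a locally square integrable function orthogonal to every $c/a_\omega$ is zero. So $\cM_E\subset\cR$.

Only the momentum remains. For $A\in\cB$ and $Y\in\cM_E$,
\[
E(A)Y=E(AY)=E(YA)=YE(A),
\]
and so $E(A)\in\cB$. Consequently $\cR=E(\cM)$ is generated by $\cM_E$ and $\cR_1=\cR\cap\cB$. An element of $\cB$ that commutes with $\cR_1$ commutes with $Q$, and is therefore a function of $Q$. It then lies in $\cR$, and indeed in its center. Central elements are conserved under the evolution of a faithful KMS state \cite{BR}, so by Section III this function is constant. Hence $\cR_1=\cB$ and $\cR=\cM$.

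\medskip\noindent{\it 4. The zero frequency, and the conclusion.}

The waves carry no information about $q_0$, but this vector can be made to eliminate itself. Take $S=\{q_0\}$. By Step 1 with $N=\{0\}$, the algebra $\cR_S$ contains all $W_\pm$. By the mean ergodic theorem $q_0$ is a limit of vectors $A\Psi$ with $A$ self-adjoint and conserved. On the algebra of conserved operators the KMS state is a trace, and for a trace every such limit has the form $T\Psi$, with $T$ a self-adjoint operator affiliated with that algebra \cite{IS}. The bounded spectral truncations $T_n$ of $T$ commute with one another, and $T_n\Psi\to q_0$. Letting $m\to\infty$ in $\{T_m\Psi,T_n\}_C=0$ shows that $T_n\in\cR_S$. Thus $q_0$ is in the closure of $\cR_S\Psi$. Step 3 gives $\cR_S=\cM$, and Step 2 shows that $q_0$ is a multiple of $\Psi$.

The condition on $q_0$ in Step 3 therefore always holds. Now take $S=1_N(L)\cK$. Steps 1 and 3 give $\cR_S=\cM$, and by Step 2 the set $S$ contains only multiples of $\Psi$. This completes the proof of the Theorem.

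\section{VI. An example}

Very little about the sub-system entered Sections IV and V. Besides the KMS vector and the factorization of $\cM$, the ingredients were Eqs.(\ref{tail}) and (\ref{eom}), the fact that operators in $\cB$ commuting with $Q$ are functions of $Q$, and the absence of non-constant conserved functions of $Q$. Consider, then, the two-level version of a double well,
\be\label{SB}
H=\half(\varepsilon\sigma_z+\Delta\sigma_x)+\half\int d\omega\,[P_\omega^2+(\omega Q_\omega+a_\omega\sigma_z)^2],
\ee
with $\Delta\ne0$. Assume Eq.(\ref{J}) and also $\int\omega^2J\,d\omega<\infty$. It is then known that, at every coupling, the evolution and a cyclic separating KMS vector exist on the product of the $2\times2$ matrices with the factor $\cM_E$ of the free thermal environment \cite{DJ,DJP}.

Set $Q=\sigma_z$. Eq.(\ref{tail}) is trivial, and a matrix commuting with $\sigma_z$ is a function of it. No non-constant function is conserved, because $\dot\sigma_z=\Delta\sigma_y$. For $\Delta=0$ the oscillators feel a constant force, and
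\[
W_t=\re^{i\Phi_0}\exp\Big[i\sigma_z\int_0^tk(s)\,ds\Big],
\]
which obeys Eq.(\ref{eom}). The tunneling term is bounded and commutes with $\re^{i\Phi_t}$. It therefore leaves Eq.(\ref{eom}) intact, by the cancellation shown in Eq.(\ref{cancel}) below.

The spectral statement and Eq.(\ref{mix}) thus hold for the spin-boson model, for every $\varepsilon$, every $\Delta\neq0$, every coupling strength and every positive temperature. Initial states in which the spin is uncorrelated with a thermal environment are included. Neither the weak coupling of refs.\cite{JP,DJ} nor the small tunneling of ref.\cite{KMS} is required.

\section{VII. Decoherence}

Return to the oscillator, and let $\alpha=\alpha_1+\alpha_2$ describe two slits, with $\alpha_1,\alpha_2\ge0$ and $\alpha_1\alpha_2=0$. The interference part of the reduced density matrix is $\rho_{12}+\rho_{12}^*$. The dispute reviewed in ref.\cite{VA} turned on whether a proposed measure of coherence confuses decoherence with the spreading of wave packets \cite{FLO,GvDA}. The quantity
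\be
{\cal C}(t)=\|\rho_{12}(t)\|_1
\ee
is free of this ambiguity, since no unitary motion of the sub-system changes it. Moreover, $2{\cal C}(t)$ bounds the interference contribution to the probability of any outcome of any measurement on the sub-system.

Take $J=\eta\omega\re^{-\omega/\omega_c}$. If $\eta=0$, the sub-system evolves unitarily and ${\cal C}$ is constant. It is not zero, because the thermal density matrix has a positive kernel. If $\eta>0$, Eq.(\ref{main}) applies with $\lan\alpha_2\alpha_1\ran=0$. Therefore
\be
\lim_{t\to\infty}\frac{{\cal C}(t)}{{\cal C}(0)}=\begin{cases}1,&\eta=0,\\ 0,&\eta>0,\end{cases}
\ee
for every potential obeying Eq.(\ref{V}) and every positive temperature. The first line is the assertion of ref.\cite{VA}, and with this measure it is elementary. The second is its converse: there is no dissipation without decoherence.

Dissipation is needed at all frequencies. Suppose that $J$ is twice continuously differentiable, obeys the first condition in Eq.(\ref{J}), and vanishes at some $\omega_0>0$. Then $J=O((\omega-\omega_0)^2)$, and $x_\omega=\omega a_\omega/(\omega_0^2-\omega^2)$ is square integrable, as is $\omega x_\omega$. The vector $(1,x_\omega)$ is an eigenvector of $B^*B$, with eigenvalue $\omega_0^2$, provided that
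\be\label{dark}
\Omega_0^2=\omega_0^2\Big[1-\int d\omega\,\frac{a_\omega^2}{\omega_0^2-\omega^2}\Big].
\ee
The right side is positive once $J$ is multiplied by a small enough constant. For that harmonic oscillator $\mu$ has an atom at $\omega_0$. With a gaussian aperture displaced from the origin, the Debye-Waller identity gives
\[
\lan\alpha\,Q(t)\,\alpha\ran=\frac{\lan\alpha Q\alpha\ran}{\lan Q^2\ran}\int d\mu(\omega)\,\frac{\coth\half\beta\omega}{2\omega}\cos\omega t ,
\]
which does not tend to zero. The second moment stays bounded, so Eq.(\ref{main}) fails. Within this smooth class, then, {\it equilibrium is restored for all potentials and all non-zero coupling strengths if and only if $J$ has no zero at a positive frequency.}

The sharp cut-off used in ref.\cite{VA} is excluded for the same reason. If $J=\eta\omega$ below $\omega_c$ and $J=0$ above it, the right side of Eq.(\ref{dark}) runs from $-\infty$ to $\infty$ as $\omega_0$ increases from $\omega_c$, and an undamped mode always exists. Such modes of a band-limited environment are well known \cite{DW}.

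Zero temperature lies outside the proof, since the equilibrium vector is then no longer separating. So do the free particle and the ohmic environment with no cut-off at all. It would be of interest to know whether Eq.(\ref{Gbound}) can be made to yield a relaxation time.

\section{Appendix}

The anharmonic model is constructed here by a limit from bounded potentials, along the lines of refs.\cite{KL,DJP}, and Eqs.(\ref{FK}) and (\ref{eom}) are established. Let $\gamma$ be the gaussian distribution of $x(0)$. By Eq.(\ref{V}), $v\in L^2(\gamma)$. Choose trigonometric polynomials $v_n\ge0$ converging to $v$ in $L^2(\gamma)$. (Approximate by a continuous function of compact support, repeat it with a long period, and take Fej\'er means.)

Araki's theory of bounded perturbations \cite{BR,DJP} supplies the following. The unitary operators
\[
\Gamma^n_t=\re^{it(L_0+v_n(Q))}\re^{-itL_0}
\]
lie in $\cM$, and define the evolution $\tau^n_t(A)=\Gamma^n_t\tau^0_t(A)\Gamma^{n*}_t$. The vector $\chi_n=\re^{-\beta(L_0+v_n(Q))/2}\Psi_0$ is cyclic, separating and KMS for it, and lies in the natural cone of $\Psi_0$. With $Z_n=\|\chi_n\|^2$, the relative entropy of the harmonic state with respect to the perturbed one is $\beta\lan v_n\ran_0+\ln Z_n$. Expanding in $v_n$ and $v_m$, and applying the Debye-Waller identity at imaginary times, gives the Feynman-Kac formula \cite{KL}
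\begin{align}\label{FKn}
&(\chi_m,f(Q)\Theta g(Q)\Theta\chi_n)\nonumber\\
&\quad=\mathbb E\big[f(x(0))g(x(\half\beta))\,\re^{-\int_0^{\beta/2}v_n-\int_{\beta/2}^\beta v_m}\big].
\end{align}

{\it The state.} The exponents in Eq.(\ref{FKn}) are non-positive and converge in mean. Hence $(\chi_m,\chi_n)\to Z$ as $m,n\to\infty$, and $Z\ge\re^{-\beta\lan v\ran_0}$ by Jensen's inequality. The unit vectors $\Psi_n=\chi_n/\sqrt{Z_n}$ therefore converge to a vector $\Psi$ obeying Eq.(\ref{FK}). The distribution of $Q$ in $\Psi_n$ is at most $\gamma/Z_n$, so that also $Q\Psi_n\to Q\Psi$. The relative entropies are bounded, and by lower semicontinuity that of the limit is finite. The limit state is thus faithful, and $\Psi$ is separating. Being in the natural cone, it is also cyclic and has conjugation $\Theta$.

{\it The evolution.} The derivative of $\Gamma^m_t\Gamma^{n*}_t$ is $i\Gamma^m_t\Gamma^{n*}_t\tau^n_t(v_m-v_n)$. Since $\Psi_n$ is stationary under $\tau^n_t$,
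\be
\|(\Gamma^{n*}_t-\Gamma^{m*}_t)\Psi_n\|\le|t|\,Z_n^{-1/2}\|v_m-v_n\|_{L^2(\gamma)} .
\ee
So $\Gamma^{n*}_t$ converges on $\Psi$, hence on $\cM'\Psi$, hence strongly, and uniformly on bounded time intervals. The groups $\re^{-it(L_0+v_n(Q))}$ then converge for both signs of $t$ to a strongly continuous unitary group, which defines $\tau_t$. One has $\tau^n_t(A)\to\tau_t(A)$ strongly, and the corresponding $U^n_t$ converge strongly to $U_t$. The KMS condition, in its form integrated against test functions, passes to the limit. Interlacing two sequences shows that nothing depends on the choice of the $v_n$.

{\it The equation of motion.} From the definition of $B$ one finds $D^2(0,y)=(k,\omega^2y)$. The harmonic motion of the test functions then gives
\[
W^0_t\equiv\tau^0_t(\re^{i\Phi_t})=\exp i\Big[\Phi_0+\int_0^tk(s)\,\tau^0_s(Q)\,ds\Big].
\]
Let $\cal N$ be the number operator of $\cH$, and $\cal D$ the domain of $({\cal N}+1)^{1/2}$ with its graph norm. On $\cal D$ a Weyl operator is differentiable in its test function. The derivative of $W^0_t$ is $ik(t)W^0_t\tau^0_t(Q)$, with no ordering correction because the two factors commute.

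As an operator on $\cal D$, $\re^{i\phi(\xi)}$ has norm at most a constant times $1+\|\xi\|$. The $j$th term of the Dyson series for $\Gamma^{n*}_t$ is an integral of Weyl operators with $\|\xi\|=O(j)$. The series therefore converges on $\cal D$, uniformly on bounded time intervals. Differentiating $W^n_t=\Gamma^n_tW^0_t\Gamma^{n*}_t$ on $\chi\in\cal D$ now yields
\begin{align}\label{cancel}
\frac{d}{dt}W^n_t\chi={}&i\Gamma^n_t\,\tau^0_t\big([v_n(Q),\re^{i\Phi_t}]\big)\Gamma^{n*}_t\chi\nonumber\\
&+ik(t)\,W^n_t\,\tau^n_t(Q)\chi ,
\end{align}
and the commutator is zero.

Write the integral of this equation for $-c$, and take its scalar product with $\Psi_n$. Since $\Psi_n$ is in the domain of $\tau^n_s(Q)$, which commutes with $W^n_s$, and since $\cal D$ is dense,
\be
(W^n_t-W^n_0)\Psi_n=i\int_0^tds\,k(s)\,W^n_sU^n_s\,Q\Psi_n .
\ee
Every factor converges as $n\to\infty$, and the integrand is bounded. The limit is the integrated form of Eq.(\ref{eom}), with a continuous integrand.

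\begin{thebibliography}{99}

\bibitem{VA} V. Ambegaokar, ``Dissipation and decoherence in a quantum oscillator,'' arXiv:quant-ph/0506087.

\bibitem{BK} R. Benguria and M. Kac, Phys. Rev. Lett. {\bf 46}, 1 (1981).

\bibitem{HM} H. Maassen, J. Stat. Phys. {\bf 34}, 239 (1984). Related uses of the method are in H. Spohn, J. Math. Phys. {\bf 38}, 2281 (1997), and F. Fidaleo and C. Liverani, J. Stat. Phys. {\bf 97}, 957 (1999).

\bibitem{MK} M. K\"onenberg, arXiv:1101.1188. For the harmonic case at small coupling, this paper also obtains the spectral statement of Section III.

\bibitem{MB} H. Maassen and D. Botvich, ``A Galton-Watson estimate for Dyson series,'' arXiv:2607.03235. The remark on convexity is in Section 3.

\bibitem{CL} A. O. Caldeira and A. J. Leggett, Ann. Phys. (N.Y.) {\bf 149}, 374 (1983).

\bibitem{JP} V. Jak\v{s}i\'c and C.-A. Pillet, Commun. Math. Phys. {\bf 178}, 627 (1996), where the problem is reduced to the spectrum of the Liouvillian; V. Bach, J. Fr\"ohlich, and I. M. Sigal, J. Math. Phys. {\bf 41}, 3985 (2000); J. Fr\"ohlich and M. Merkli, Commun. Math. Phys. {\bf 251}, 235 (2004); W. De Roeck and A. Kupiainen, {\it ibid.} {\bf 305}, 797 (2011).

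\bibitem{DJ} J. Derezi\'nski and V. Jak\v{s}i\'c, Ann. Henri Poincar\'e {\bf 4}, 739 (2003).

\bibitem{KMS} M. K\"onenberg, M. Merkli, and H. Song, ``Ergodicity of the spin-boson model for arbitrary coupling strength,'' arXiv:1403.3634.

\bibitem{JSM} J. S. M{\o}ller, ``Fully coupled Pauli-Fierz systems at zero and positive temperature,'' arXiv:1210.7500. For the physical context see A. S. Trushechkin, M. Merkli, J. D. Cresser, and J. Anders, arXiv:2110.01671.

\bibitem{JPcl} V. Jak\v{s}i\'c and C.-A. Pillet, ``Ergodic properties of classical dissipative systems I,'' Acta Math. {\bf 181}, 245 (1998). The singular spectrum is there also excluded by harmonic analysis, without perturbation theory.

\bibitem{AW} H. Araki and E. J. Woods, J. Math. Phys. {\bf 4}, 637 (1963).

\bibitem{BR} O. Bratteli and D. W. Robinson, {\it Operator Algebras and Quantum Statistical Mechanics}, 2nd ed. (Springer, 1987 and 1997), Sections 2.5, 5.3, 5.4 and 6.2.

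\bibitem{HA} V. Hakim and V. Ambegaokar, Phys. Rev. A {\bf 32}, 423 (1985).

\bibitem{DA} G. F. Dell'Antonio, Commun. Pure Appl. Math. {\bf 20}, 413 (1967).

\bibitem{HK} R. H{\o}egh-Krohn, J. Math. Phys. {\bf 9}, 2075 (1968); C. W. Gardiner and M. J. Collett, Phys. Rev. A {\bf 31}, 3761 (1985). Eq.(\ref{cook}) is Cook's estimate. Step 1 of Section V is a thermal analogue of the known fact that bound states are annihilated by the asymptotic annihilation operators.

\bibitem{PK} See, e.g., P. Koosis, {\it Introduction to $H_p$ Spaces}, 2nd ed. (Cambridge, 1998).

\bibitem{MT} M. Takesaki, J. Funct. Anal. {\bf 9}, 306 (1972).

\bibitem{IS} I. E. Segal, Ann. Math. {\bf 57}, 401 (1953).

\bibitem{DJP} J. Derezi\'nski, V. Jak\v{s}i\'c, and C.-A. Pillet, Rev. Math. Phys. {\bf 15}, 447 (2003).

\bibitem{FLO} G. W. Ford, J. T. Lewis, and R. F. O'Connell, Phys. Rev. A {\bf 64}, 032101 (2001); G. W. Ford and R. F. O'Connell, {\it ibid.} {\bf 70}, 026102 (2004).

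\bibitem{GvDA} D. Gobert, J. von Delft, and V. Ambegaokar, Phys. Rev. A {\bf 70}, 026101 (2004).

\bibitem{DW} A. Dhar and K. Wagh, arXiv:cond-mat/0604170.

\bibitem{KL} A. Klein and L. J. Landau, J. Funct. Anal. {\bf 42}, 368 (1981).

\end{thebibliography}
\end{document}
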